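# Schauder estimates for entropic optimal transport, uniformly in the regularisation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gvalani and Koch proved a gradient-BMO estimate for entropic optimal transport at scales above the entropic length $\varepsilon$. Later work upgraded it to uniform $C^{1,1}$ bounds for the potentials. Under the same local smallness hypothesis, we prove the full Schauder theory: $C^{k,\alpha}$ densities give $C^{k+2,\alpha}$ bounds for the potentials, for every $k\ge0$, with constants independent of $\varepsilon$. There is no restriction on the scale and no $\varepsilon$-dependent error term. We deduce $C^{k+2}_{\rm loc}$ convergence to the Brenier potential on its regular set, and sharp rates on smooth uniformly convex domains.

## 1. Introduction

### 1.1 Setting

Let $\lambda,\mu$ be finite measures on $\mathbb R^d$ with equal mass and finite second moments. We identify a measure with its density wherever it has one. Let $\pi\in\Pi(\lambda,\mu)$ minimise
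$$\int|x-y|^2\,d\pi+\varepsilon^2\int\log\frac{d\pi}{d(\lambda\otimes\mu)}\,d\pi .$$
Put $h=\varepsilon^2/2$ and $\sigma=\sqrt h$. It is classical [N] that
$$\pi=e^{(x\cdot y-\varphi(x)-\psi(y))/h}\,\lambda\otimes\mu,\qquad 
\varphi(x)=h\log\int e^{(x\cdot y-\psi(y))/h}d\mu(y), \tag{1.1}$$
with the symmetric formula for $\psi$. These formulas define convex functions on $\mathbb R^d$, finite and analytic in any ball where the corresponding marginal has a positive density.

Let $\pi_x=e^{(x\cdot y-\varphi(x)-\psi(y))/h}\mu(dy)$ be the law of $y$ given $x$, and let $\pi_y^*$ be the law of $x$ given $y$. Then
$$\int e^{\xi\cdot y/h}d\pi_x=e^{(\varphi(x+\xi)-\varphi(x))/h}. \tag{1.2}$$
So $h^{m-1}D^m\varphi(x)$ is the $m$-th cumulant of $\pi_x$. In particular, $\pi_x$ has mean $\nabla\varphi(x)$ and covariance $hD^2\varphi(x)$.

As in [GK1], set $\#_r=(B_r\times\mathbb R^d)\cup(\mathbb R^d\times B_r)$ and
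$$E(\pi,r)=\frac1{r^{d+2}}\int_{\#_r}|x-y|^2d\pi,\qquad 
\mathcal D(r)=r^{2\alpha}\big([\lambda]_{\alpha,B_r}^2+[\mu]_{\alpha,B_r}^2\big)+|\lambda(0)-\mu(0)|^2 .$$
We introduce a different excess. Let $\gamma_x=N(x,hI)$, with density $\gamma(x,y)$. With $W_1$ the 1-Wasserstein distance, put
$$W(x)=W_1(\pi_x,\gamma_x),\quad W^*(y)=W_1(\pi^*_y,\gamma_y),\quad 
X(\pi,r)^2=\frac1{r^{d+2}}\int_{B_r}\big(W^2+(W^*)^2\big).$$

### 1.2 Best previously known results

For $\varepsilon=0$, Goldman and Otto [GO] showed that smallness of $E+\mathcal D$ gives a $C^{2,\alpha}$ estimate for the Brenier potential; see also [DF]. For $\varepsilon>0$, the following is known.

* The main theorem of Gvalani and Koch [GK1] states that if $E(\pi,1)+\mathcal D(1)+\varepsilon^2$ is small, then for $\varepsilon\ll r\le1$,
$$\min_{A,b}\frac1{r^{d+2}}\int_{\#_r}|y-Ax-b|^2d\pi\lesssim E(\pi,1)+\mathcal D(1)+\frac{\varepsilon^2}{r^2}. \tag{1.3}$$
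Their Campanato variant with exponent $\beta>0$ has the error $\varepsilon^2/r^{2+2\beta}$, which diverges at $r\sim\varepsilon$.
* Baasandorj, Di Marino and Gerolin [BDG] proved uniform $C^{1,\beta}$ bounds for the potentials, for some $\beta<1$.
* For Hölder densities and a bi-$C^{1,\alpha}$ Brenier map, Gvalani and Koch [GK2] proved uniform interior bounds on $D^2\varphi$, and convergence in $C^{1,\beta}_{\rm loc}$ for $\beta<1$. Cheng, Koch and Xiao [CKX] obtained two-sided Hessian bounds up to the boundary. For Hessian bounds under log-concavity, see [CP].
* Rates for $\nabla\varphi$ in $L^2$ are in [PN, MS]. Mulcahy and Pal [MP] identified the term of order $h$ in $L^2$ for strongly log-concave marginals. López-Rivera [L] obtained the locally uniform rate $h^{1/(d+4)}$ under convexity assumptions. González-Sanz and Nutz [GN] proved sharp uniform rates for quadratic regularisation, and noted that such a theory was not available in the entropic case.

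To my knowledge, the uniform local theory thus stops at bounded Hessians.

### 1.3 New results

We take the macroscopic radius to be $1$ and $\lambda(0)=1$. The general case follows by the scalings in §1.4.

**Theorem 1.** Let $\alpha\in(0,1)$. There are $\eta,C>0$, depending only on $d$ and $\alpha$, such that the following holds for every $\varepsilon>0$. Suppose that $\lambda,\mu$ have $C^{0,\alpha}$ densities in $B_1$, that $\lambda(0)=1$, and that
$$E(\pi,1)+\mathcal D(1)\le\eta .$$

**(a)** We have $X(\pi,1)^2+\varepsilon^2\le CE(\pi,1)$, and
$$\|\nabla\varphi-\mathrm{id}\|_{C^{1,\alpha}(B_{1/2})}+\|\nabla\psi-\mathrm{id}\|_{C^{1,\alpha}(B_{1/2})}\le C\big(X(\pi,1)+\mathcal D(1)^{1/2}\big).$$

**(b)** Let $k\ge0$ and $\|\lambda\|_{C^{k,\alpha}(B_1)}+\|\mu\|_{C^{k,\alpha}(B_1)}\le M$. Then
$$\|\nabla\varphi\|_{C^{k+1,\alpha}(B_{1/4})}\le C',\qquad \|D^m\varphi\|_{L^\infty(B_{1/4})}\le C'_m\,\varepsilon^{k+2+\alpha-m}\quad(m\ge k+3),$$
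and likewise for $\psi$. The constants depend only on $d,\alpha,k,M$, and on $m$ for $C_m'$.

No regularity of the marginals is assumed outside $B_1$. Theorem 1 contains (1.3) and identifies its error term as a conditional variance.

**Corollary 2.** Under the hypotheses of Theorem 1, (1.3) holds for all $r\in(0,1]$. Moreover, let $\delta^2=E(\pi,1)+\mathcal D(1)$, let $x_0\in B_{1/4}$, and let $L$ be the affine Taylor polynomial of $\nabla\varphi$ at $x_0$. Then for all $r\in(0,1/4]$,
$$\Big|\frac1{\lambda(B_r(x_0))}\int_{B_r(x_0)\times\mathbb R^d}|y-L(x)|^2d\pi-h\Delta\varphi(x_0)\Big|\le C\big(\delta^2r^{2+2\alpha}+\delta hr^\alpha\big).$$

In the next two theorems, $\lambda,\mu$ are fixed compactly supported probability densities, $T_0=\nabla\varphi_0$ is the Brenier map, and we write $\varphi_h$ for $\varphi$.

**Theorem 3.** Suppose $T_0$ restricts to a $C^1$ diffeomorphism $U\to V$ between open sets on which $\lambda$ and $\mu$, respectively, are positive and $C^{k,\alpha}_{\rm loc}$. Then $(\nabla\varphi_h)_{0<h\le1}$ is bounded in $C^{k+1,\alpha}_{\rm loc}(U)$. As $h\to0$, it converges to $T_0$ in $C^{k+1,\beta}_{\rm loc}(U)$ for every $\beta<\alpha$.

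For $C^{k,\alpha}$ densities bounded above and below on bounded open sets, $U$ can be taken of full measure [DF]. If both sets are convex, $U$ is the whole source domain [C1].

**Theorem 4.** Let $\lambda,\mu$ be supported on the closures of bounded convex domains $\Omega,\Omega'$, and be positive and $C^{k,\alpha}$ there. Assume $T_0:\overline\Omega\to\overline{\Omega'}$ is a $C^1$ diffeomorphism. If $k\ge1$, assume also that $\partial\Omega$ and $T_0$ are $C^{2,\alpha}$. Then for every open $K\Subset\Omega$ there is $C$ such that, for $\varepsilon\le1$,
$$\|\nabla\varphi_h-T_0\|_{C^{0,\alpha}(K)}\le C\varepsilon\quad(k=0),\qquad 
\|\nabla\varphi_h-T_0\|_{C^{k-1,\alpha}(K)}\le C\varepsilon^2\quad(k\ge1),$$
$$\|D^{k+2}(\varphi_h-\varphi_0)\|_{L^\infty(K)}\le C\varepsilon^\alpha\quad(k\ge0).$$

The assumptions on $T_0$ hold for smooth uniformly convex domains, by [C2, U] and linear oblique-derivative theory. Section 6 shows that the exponent $k+2+\alpha$ and the rates $\varepsilon^2$ and $\varepsilon^\alpha$ are optimal. It also shows that the $C^{2,\alpha}$ bound fails at the boundary.

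### 1.4 Method and symmetries

The argument of [GK1] treats the entropy as an error. We compare instead with the Gaussian plan $\gamma$, which is an exact solution for every $h$. A Caccioppoli inequality for the relative entropy then gives an improvement of flatness for $X$ with no additive error. This uses (1.1), so it does not cover the abstract quasi-minimisers also studied in [GK1].

The affine Campanato iteration follows [GO], and combining blow-up with a Caccioppoli inequality is the classical scheme of [E]. Laplace's method was used to relate (1.1) to the Monge–Ampère equation in [B].

Plans of the form (1.1) are preserved by exchanging $x$ and $y$, and by two further operations.

* **Affine change:** $\pi\mapsto c\,(A(x-a),A^{-1}(y-b))_\#\pi$, with $c>0$ and $A$ symmetric positive definite. It preserves $h$. The new potentials are $\varphi(a+A^{-1}\cdot)$ and $\psi(b+A\,\cdot)$, up to affine functions.
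* **Rescaling at radius $r$:** $\pi\mapsto r^{-d}(x/r,y/r)_\#\pi$. It replaces $h$ by $h/r^2$ and $\varphi$ by $r^{-2}\varphi(r\,\cdot)$, up to a constant. It turns $E,\mathcal D,X$ at radius $r$ into the same quantities at radius $1$.

## 2. Improvement of flatness

Call $\pi$ **$\delta$-flat** if $h\le1$, the marginals have continuous densities in $B_1$, and
$$X(\pi,1)\le\delta,\qquad\|\lambda-1\|_{L^\infty(B_1)}+\|\mu-1\|_{L^\infty(B_1)}\le\delta .$$
In this section $\delta>0$ is below a small dimensional constant. The symbol $o(1)$ refers to $\delta+h\to0$, uniformly over $\delta$-flat plans. Every statement has a symmetric version with $x$ and $y$ exchanged.

Let $f$ and $g$ be $\varphi-|\cdot|^2/2$ and $\psi-|\cdot|^2/2$, minus their means over $B_1$. Then
$$\nabla f(x)=\int y\,d(\pi_x-\gamma_x),\qquad|\nabla f|\le W,\qquad\|f\|_{H^1(B_1)}\le C\delta. \tag{2.1}$$
Convexity gives $(\nabla f(x')-\nabla f(x))\cdot(x'-x)\ge-|x'-x|^2$. So if $|\nabla f(x)|=m$ at some $x\in B_{7/8}$, then $|\nabla f|\ge m/4$ on a cone of fixed aperture and length $\min(m/4,1/8)$. Therefore
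$$\|f\|_{W^{1,\infty}(B_{7/8})}\le C\delta^{2/(d+2)}. \tag{2.2}$$

For $x,x'\in B_1$, put $J_{x,x'}(y)=\exp\big((|y-x'|^2-|y-x|^2)/2h\big)$. By (1.1),
$$e^{f(x)/h}\pi_x=J_{x,x'}\,e^{f(x')/h}\pi_{x'},\qquad\gamma_x=J_{x,x'}\gamma_{x'}. \tag{2.3}$$

The first lemma controls long trajectories linearly in $\delta$, however small $\delta$ is compared with $h$.

**Lemma 5 (tails).** Fix $\rho\in(0,1/8]$. Let $\mathcal T_\rho(x)$ be the supremum of $|\int\zeta\,d(\pi_x-\gamma_x)|$ over 1-Lipschitz functions $\zeta$ vanishing on $B_\rho(x)$. Then $\|\mathcal T_\rho\|_{L^2(B_{3/4})}=o(\delta)$.

*Proof.* Take a finite smooth $0$-homogeneous partition of unity $(\chi_j)$ on $\mathbb R^d\setminus\{0\}$, with $\chi_j$ supported in $\{z\cdot e_j\ge\frac34|z|\}$ for a unit vector $e_j$. Let $x\in B_{3/4}$ and $x'\in B_{\rho/8}(x+\rho e_j/2)\subset B_{7/8}$. If $z=y-x$ lies in the $j$-th cone and $|z|\ge\rho$, then
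$$h\log J_{x,x'}(y)=-(x'-x)\cdot z+\tfrac12|x'-x|^2\le-\tfrac14\rho|z|+\tfrac15\rho^2\le-\tfrac1{20}\rho|z|. \tag{2.4}$$
Put $\zeta_j=\zeta\,\chi_j(\cdot-x)$. By (2.4), the supremum and the Lipschitz constant of $\zeta_jJ_{x,x'}$ are at most $C_\rho e^{-\rho^2/(30h)}$. Hence, by (2.3),
$$\Big|\int\zeta_j\,d(\pi_x-\gamma_x)\Big|\le C_\rho e^{-\rho^2/(30h)}e^{|f(x)-f(x')|/h}\Big(W(x')+\frac{|f(x)-f(x')|}h\Big).$$
For small $\delta$, (2.2) gives $|f(x)-f(x')|\le\rho^2/60$. Averaging in $x'$ and summing in $j$ yields
$$\mathcal T_\rho(x)\le C_\rho h^{-1}e^{-\rho^2/(60h)}(\delta+|f(x)|).$$
Conclude with (2.1). ∎

**Lemma 6 (the entropic scale).** If $\pi$ is $\delta$-flat and $h\ge h_*>0$, then
$$|D^2\varphi(0)-I|+|D^3\varphi(0)|\le C(d,h_*)\,\delta.$$

*Proof.* Let $m_x=e^{f(x)/h}\pi_x-\gamma_x$, so that $m_0=J_{0,x'}m_{x'}$. For $x'\in B_{7/8}$ and bounded Lipschitz $\zeta$, (2.2) gives
$$\Big|\int\zeta\,dm_{x'}\Big|\le C\big(\mathrm{Lip}(\zeta)\,W(x')+\|\zeta\|_\infty|f(x')|\big).$$
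Split a monomial $P$ of degree at most $3$ into a smooth compactly supported piece and pieces supported in the above cones outside $B_{1/8}$. By (2.4), each piece multiplied by $J_{0,x'}$ is bounded and Lipschitz, uniformly for $x'$ in a ball of radius $1/64$. Averaging in $x'$ gives $|\int P\,dm_0|\le C\delta$.

The case $P=1$ gives $|e^{f(0)/h}-1|\le C\delta$. So the first three moments of $\pi_0$, and hence its first three cumulants, are within $C\delta$ of those of $\gamma_0$. ∎

**Lemma 7 (Caccioppoli inequality).** Let $\pi$ be $\delta$-flat, and put $N=\|f\|_{L^2(B_1)}+\|g\|_{L^2(B_1)}$. Then
$$X(\pi,1/2)^2\le C(d)\,N\delta+o(\delta^2).$$

*Proof. Step 1: an entropy bound.* Put $F=f-h\log\lambda$ and $G=g-h\log\mu$. For some constant $c_0$, the density of $\pi$ on $B_1\times B_1$ is
$$\pi(x,y)=\gamma(x,y)\,e^{-(F(x)+G(y)+c_0)/h}.$$
Also $\|F\|_{L^2}+\|G\|_{L^2}\le CN'$, where $N'=N+h\delta$.

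Take $\chi\in C_c^\infty(B_1)$ with $0\le\chi\le1$ and $\chi=1$ on $B_{3/4}$, and set $\omega(x,y)=\chi(x)\chi(y)$. Then
$$\Big|\int\omega\,(\pi-\gamma)\,dy\Big|=\chi(x)\Big|\lambda(x)\int\chi\,d\pi_x-\int\chi\,d\gamma_x\Big|\le C(W(x)+\delta), \tag{2.5}$$
and symmetrically. In particular, $Z_\pi=\iint\omega\pi$ and $Z_\gamma=\iint\omega\gamma\ge c$ differ by $O(\delta)$.

Jensen's inequality for the probability measures $\omega\gamma/Z_\gamma$ and $\omega\pi/Z_\pi$ gives
$$-\frac1{Z_\gamma}\iint\omega(F+G)\gamma\ \le\ c_0+h\log\frac{Z_\pi}{Z_\gamma}\ \le\ -\frac1{Z_\pi}\iint\omega(F+G)\pi .$$
Both measures have bounded marginal densities, so $|c_0|\le CN'$. By (2.5) and Cauchy–Schwarz,
$$h\iint\omega\,(\pi-\gamma)\log\frac\pi\gamma=\iint\omega\,(F+G+c_0)(\gamma-\pi)\le CN'\delta .$$
Let $\Phi(t)=t\log t-t+1$ and $H(x)=\int_{B_{3/4}}\Phi(\pi/\gamma)\,\gamma\,dy$. Since $0\le\Phi(t)\le(t-1)\log t$, we obtain
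$$h\int_{B_{1/2}}H\le CN'\delta. \tag{2.6}$$

*Step 2: from entropy to $W$.* Fix $x\in B_{1/2}$. Let $\nu$ equal $\lambda(x)\pi_x$ on $B_{3/4}$ and $\gamma_x$ elsewhere. Its mass $Z$ is at most $3$, and
$$H(x)=\Phi(Z)+Z\,\mathrm{KL}(\nu/Z\,|\,\gamma_x).$$
We use $\Phi(Z)\ge c(Z-1)^2$ and Talagrand's inequality [T], which gives $W_1(\cdot,\gamma_x)^2\le2h\,\mathrm{KL}(\cdot\,|\,\gamma_x)$. If $\zeta$ is 1-Lipschitz and $\zeta(x)=0$, then $|\int\zeta\,d\gamma_x|\le C\sigma$, and so
$$\Big|\int\zeta\,d(\nu-\gamma_x)\Big|\le\sqrt{2hZH(x)}+C\sigma|Z-1|\le C\sqrt{hH(x)} .$$
If $\zeta$ is also supported in $B_{3/4}$, it follows that $|\int\zeta\,d(\pi_x-\gamma_x)|\le C(\sqrt{hH(x)}+\sigma\delta)$.

Split a general $\zeta$ with a cut-off between $B_{1/8}(x)$ and $B_{1/4}(x)$. This gives
$$W\le C\big(\sqrt{hH}+\sigma\delta+\mathcal T_{1/8}\big)\quad\text{on }B_{1/2}.$$
Now square, integrate, and apply (2.6) and Lemma 5. The same argument applies to $W^*$. ∎

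**Lemma 8 (linearisation).** Let $\pi^n$ be $\delta_n$-flat, with $\delta_n+h_n\to0$ and $\|\lambda_n-1\|_\infty+\|\mu_n-1\|_\infty=o(\delta_n)$. Along a subsequence, $f_n/\delta_n\to w$ and $g_n/\delta_n\to w^*$ in $L^2(B_1)$, with $\|\nabla w\|_{L^2(B_1)}\le1$. In $B_{3/4}$, $w$ is harmonic and $w+w^*$ is constant.

*Proof.* By (2.1), we may assume convergence weakly in $H^1$ and strongly in $L^2$. We drop the index $n$.

Fix $\Xi\in C_c^\infty(B_{3/4}\times B_{3/4})$. Disintegrating $\iint\Xi\,(\pi-\gamma)$ in both orders gives
$$\int\!\!\int\Xi(x,\cdot)\,d(\pi_x-\gamma_x)\,dx=\int\!\!\int\Xi(\cdot,y)\,d(\pi_y^*-\gamma_y)\,dy+o(\delta).$$
The first-order Taylor remainder of $\Xi(x,\cdot)$ at $x$ is the sum of a $C\rho$-Lipschitz function and a $C$-Lipschitz function vanishing on $B_\rho(x)$. So the inner integral on the left equals
$$\nabla_y\Xi(x,x)\cdot\nabla f(x)+O\big(\rho W(x)+\mathcal T_\rho(x)\big),$$
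and similarly on the right. Divide by $\delta$, let $n\to\infty$ using Lemma 5, and then let $\rho\to0$:
$$\int\nabla_y\Xi(x,x)\cdot\nabla w\,dx=\int\nabla_x\Xi(x,x)\cdot\nabla w^*\,dx .$$
Let $\zeta$ be a test function and $\xi$ a test vector field in $B_{3/4}$, and let $\chi\in C_c^\infty(B_{3/4})$ equal $1$ near their supports. The choice $\Xi=\chi(x)\zeta(y)$ gives $\Delta w=0$. The choice $\Xi=\chi(y)\,\xi(x)\cdot(y-x)$ gives $\nabla w+\nabla w^*=0$. ∎

**Proposition 9 (one step).** There are $\theta\in(0,1/8]$, $\kappa\in(0,\theta^2]$ and $C_1$, depending only on $d,\alpha$, with the following property. Let $\pi$ be $\delta$-flat, with
$$\delta,h\le\kappa,\qquad\|\lambda-1\|_{L^\infty(B_1)}+\|\mu-1\|_{L^\infty(B_1)}\le\kappa\delta .$$
Then there is an affine change $\hat\pi=c\,(Ax,A^{-1}(y-b))_\#\pi$ such that
$$|A-I|+|b|+|c-1|\le C_1\delta,\qquad\hat\lambda(0)=\hat\mu(0)=1,\qquad X(\hat\pi,\theta)\le\theta^\alpha\delta .$$

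*Proof.* The constants $C_1$ and $\theta$ are specified below, independently of $\kappa$. If no $\kappa$ works, there is a sequence of counterexamples satisfying the hypotheses of Lemma 8. With $w$ the resulting limit, and omitting the index $n$, set
$$b=\delta\nabla w(0),\qquad A=t\,e^{\delta D^2w(0)/2},\qquad t^{2d}=\frac{\lambda(0)}{\mu(b)},\qquad c=(\lambda(0)\mu(b))^{-1/2}.$$
Since $\Delta w(0)=0$, we have $\det A=t^d$, and so $\hat\lambda(0)=\hat\mu(0)=1$. Also $c,t=1+o(\delta)$, so the new densities are $1+o(\delta)$ on $B_{1/2}$. Interior estimates for $w$ give the first claimed bound for large $n$, with $C_1=C_1(d)$.

Up to constants, $\hat\varphi(x)=\varphi(A^{-1}x)-b\cdot A^{-1}x$ and $\hat\psi(y)=\psi(Ay+b)$. Let $P$ be the quadratic Taylor polynomial of $w$ at $0$. Then, in $L^2(B_{1/2})$ modulo constants,
$$\frac{\hat\varphi-|\cdot|^2/2}\delta\to w-P,\qquad\frac{\hat\psi-|\cdot|^2/2}\delta\to P-w,\qquad\text{where }|w-P|\le C|x|^3. \tag{2.7}$$
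The image of $\gamma_x$ under $y\mapsto A^{-1}(y-b)$ is within $C\delta$ of $\gamma_{Ax}$ in $W_1$. Thus $\hat W(Ax)\le2W(x)+C\delta$, and similarly for $W^*$. Setting $a(r)=\limsup_nX(\hat\pi,r)/\delta$, we obtain $a(1/2)\le C(d)$.

Suppose $a(r)\le Lr$ for some $r\le1/2$. For large $n$, the rescaling of $\hat\pi$ at radius $r$ is $2Lr\delta$-flat. By (2.7), it has $N\le(Cr+o(1))\delta$. Lemma 7 gives $a(r/2)^2\le CLr^2$, which is at most $(Lr/2)^2$ if $L=L(d)$ is large.

By induction, $a(2^{-j})\le L2^{-j}$ for all $j\ge1$. Choosing $\theta=2^{-j}\le1/8$ with $L\theta<\theta^\alpha$ gives a contradiction. ∎

## 3. Proof of Theorem 1(a) and Corollary 2

Write $E,\mathcal D,X$ for the values at radius $1$.

**Step 1: $h$ and $X$ are small.** The densities are within $C\mathcal D^{1/2}$ of $1$ on $B_1$. Let $S_\pm=B_{1/4}(\pm e_1/2)$. For small $\eta$, Chebyshev's inequality gives $\pi(S_\pm\times S_\pm)\ge c$ and $\pi(S_\pm\times S_\mp)\le4E$. Formula (1.1) implies the cyclical invariance of [BGN]:
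$$\pi(x,y)\pi(x',y')=e^{(x-x')\cdot(y-y')/h}\pi(x,y')\pi(x',y).$$
Integrating gives $c^2\le16e^{4/h}E^2$, so $h\to0$ as $\eta\to0$. Since $W(x)\le\int|y-x|\,d\pi_x+C\sigma$, we also have
$$X^2\le C(E+h). \tag{3.1}$$
Thus $\delta:=X+\mathcal D^{1/2}$ is small. If it vanishes, replace it by an arbitrarily small positive number.

**Step 2: iteration.** Fix $x_0\in B_{3/4}$. Translate both variables by $x_0$ and rescale at radius $1/4$ to get a plan $\pi^0$. Put
$$r_j=\theta^j/4,\qquad h_j=h/r_j^2,\qquad\delta_j=L\theta^{j\alpha}\delta .$$
We choose $L$ large, and then $\eta$ so small that $\sum_j\delta_j\le\kappa$ and $h_0\le\kappa$.

As long as $h_j\le\kappa$, apply Proposition 9 to $\pi^j$ with $\delta_j$, and rescale at radius $\theta$ to define $\pi^{j+1}$. We check that the hypotheses hold. For $j=0$ they hold if $L$ is large. Each step gives $X(\pi^{j+1},1)\le\delta_{j+1}$ and makes both densities equal to $1$ at the origin. It multiplies their Hölder seminorms on $B_1$ by at most $(1+C\delta_j)\theta^\alpha$. So these seminorms for $\pi^j$ sum to at most $C\theta^{j\alpha}\delta$, with $C$ independent of $L$. This is at most $\kappa\delta_j$ for $L$ large.

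Let $j_*$ be the first index with $h_{j_*}>\kappa$. Then $h_{j_*}\le1$ and $r_{j_*}\simeq\sigma$. For $j\le j_*$, the first potential of $\pi^j$ is
$$r_j^{-2}\varphi(x_0+r_jM_j\,\cdot)+\text{affine},\qquad|M_j-I|\le C\delta .$$
Lemma 6, applied to $\pi^{j_*}$, gives
$$|D^2\varphi(x_0)-I|\le C\delta,\qquad|D^3\varphi(x_0)|\le C\delta\sigma^{\alpha-1}\qquad(x_0\in B_{3/4}). \tag{3.2}$$

**Step 3: conclusion.** For $x_0\in B_{5/8}$ and every $r\in(0,1/8]$,
$$\min_{A,b}\int_{B_r(x_0)}|\nabla\varphi(x)-Ax-b|^2dx\le C\delta^2r^{d+2+2\alpha}.$$
For $r\ge r_{j_*}/2$, this follows from (2.1) applied to the plans $\pi^j$. For smaller $r$, it follows from (3.2) and Taylor's formula.

Since $\|\nabla\varphi-\mathrm{id}\|_{L^2(B_1)}\le\delta$, Campanato's characterisation of $C^{1,\alpha}$ [Ca] gives $\|\nabla\varphi-\mathrm{id}\|_{C^{1,\alpha}(B_{1/2})}\le C\delta$. The same holds for $\psi$. Finally, $E\ge\int_{B_{1/2}}h\Delta\varphi\,d\lambda\ge ch$. With (3.1), this proves Theorem 1(a). ∎

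We record two consequences. Write $T=\nabla\varphi$ and $T^*=\nabla\psi$. After decreasing $\eta$, both maps are within $1/100$ of the identity in $C^1(B_{3/4})$. Chernoff's bound and (1.2) give
$$\pi_x\{|y-T(x)|>t\}\le2d\,e^{-t^2/(4dh)}\qquad(x\in B_{1/2},\ t\le1/4). \tag{3.3}$$
Moreover,
$$|T^*(T(x))-x|\le C\sigma\qquad(x\in B_{1/2}). \tag{3.4}$$
To see this, let $S=B_\sigma(x)\times B_{L\sigma}(T(x))$ with $L=L(d)$ large. The covariance formula gives both $\pi(S)\ge c\sigma^d$ and $\int_S|x'-T^*(y)|^2d\pi(x',y)\le C\sigma^{d+2}$. So some point of $S$ satisfies $|x'-T^*(y)|\le C\sigma$, and (3.4) follows because $T^*$ is Lipschitz. The symmetric versions of (3.3) and (3.4) also hold.

*Proof of Corollary 2.* For any affine map $L$,
$$\int|y-L(x)|^2d\pi_x=|T(x)-L(x)|^2+h\Delta\varphi(x).$$
With Theorem 1(a), this gives the second assertion.

For (1.3), we may assume $r\le1/4$. Let $x_1\in B_{1/4}$ solve $T(x_1)=0$, and let $L$ be affine with $L(0)=T(0)$ and $DL=\int_0^1DT(tx_1)\,dt$. Then $L(x_1)=0$. On $B_r$ we have $|T-L|\le C\delta r$ and, by (3.4), $|T^*-L^{-1}|\le C(\delta r+\sigma)$. Apply the displayed identity on $B_r\times\mathbb R^d$, and its symmetric version with $L^{-1}$ on $\mathbb R^d\times B_r$. ∎

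## 4. Proof of Theorem 1(b)

Put $\bar s=k+\alpha$. For non-integer $s$, let $C^s$ denote the usual Hölder space. If $h$ is bounded below, (1.2) and part (a) bound an exponential moment of $\pi_x$ for $x\in B_{1/4}$, and hence all derivatives of $\varphi$ there. So we may assume that $h$ is small.

Let $\mathcal N_\Sigma$ be the centred Gaussian density with covariance $\Sigma$, and let $\tilde\varphi=(\varphi-\varphi(0))\mathbf 1_{B_{1/2}}$.

**Proposition 10.** Let $s,s'$ be non-integers with $\alpha\le s\le s'\le\min(s+\alpha,\bar s)$. Let $|x_0|\le0.45$ and $B_{\rho_0}(x_0)\subset B_{1/2}$, and suppose $\|\nabla\varphi\|_{C^{s+1}(B_{\rho_0}(x_0))}\le M'$. Then for every integer $m>s'+2$ and all small $h$,
$$|D^m(\tilde\varphi*\mathcal N_{r^2I})(x_0)|\le Cr^{s'+2-m}\qquad(\sigma\le r\le1), \tag{4.1}$$
$$|D^m\psi(T(x_0))|\le C\sigma^{s'+2-m}. \tag{4.2}$$
The constant and the smallness of $h$ depend only on $d,\alpha,k,s,s',m,M,M',\rho_0$.

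*Proof. Step 1: interpolation with a smooth model.* Translate $x$ by $x_0$ and $y$ by $T(x_0)$. We may then assume $\varphi(0)=0$, $\nabla\varphi(0)=0$ and, by (3.4), $|\nabla\psi(0)|\le C\sigma$. Put
$$A=D^2\varphi(0),\quad q(x)=\tfrac12x\cdot Ax,\quad\Sigma_*=hA^{-1},\quad\ell=\log\lambda,\quad\langle x\rangle=|x|+\sigma .$$
Let $P_\varphi$ be the Taylor polynomial of $\varphi$ at $0$ of degree $\lfloor s\rfloor+2$. Let $P_\ell,P_\lambda,P_\mu$ be the Taylor polynomials of $\ell,\lambda,\mu$ of degree $k$. Let $\chi$ be a standard cut-off between $B_\rho$ and $B_{2\rho}$. For $t\in[0,1]$, define
$$Q_t=q+\chi\big((1-t)P_\varphi+t\varphi-q\big),\qquad\ell_t=\chi\big((1-t)P_\ell+t\ell\big),\qquad u_t=Q_t-h\ell_t .$$
We have $|D^2Q_t-A|\le C\rho^\alpha$. So we can fix $\rho\le\min(\rho_0/2,1/10)$, independently of $h$, such that on $\mathbb R^d$
$$\tfrac12I\le D^2Q_t\le2I,\qquad|\ell_t|\le C,\qquad|D^2Q_t(x)-A|+|\ell_t(x)-\ell(0)|\le C|x|^\alpha .$$
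The derivative $F=\partial_tu_t$ equals $F_1-hF_2$, where $F_1=\chi(\varphi-P_\varphi)$ and $F_2=\chi(\ell-P_\ell)$. These are compactly supported and satisfy
$$|F_1|\le C|x|^{s+2},\qquad|\nabla F_1|\le C|x|^{s+1},\qquad|F_2|\le C|x|^{\bar s}. \tag{4.3}$$

Define
$$v_t(y)=h\log\int e^{(x\cdot y-u_t(x))/h}dx,\qquad p_t(x|y)=e^{(x\cdot y-u_t(x)-v_t(y))/h}.$$
Write $y=\nabla Q_t(\xi)$, so that $|y|/2\le|\xi|\le2|y|$. By Taylor's formula,
$$\sigma^dp_t(\xi+\sigma z|y)=\frac1{Z_t(\xi)}\exp\Big(-\int_0^1(1-\tau)D^2Q_t(\xi+\tau\sigma z)[z,z]\,d\tau+\ell_t(\xi+\sigma z)\Big), \tag{4.4}$$
where $Z_t(\xi)\simeq1$ is the integral of the exponential in $z$.

Let $\Gamma$ denote any function of the form $C\sigma^{-d}e^{-c|\cdot|^2/h}$, with constants that may change. Then (4.4) gives
$$p_t(x|y)\le\Gamma(x-\xi),\qquad|p_t(x|y)-\mathcal N_{\Sigma_*}(x-\xi)|\le\langle\xi\rangle^\alpha\,\Gamma(x-\xi). \tag{4.5}$$
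Powers of $|x-\xi|/\sigma$ can be absorbed into $\Gamma(x-\xi)$. In particular, $\langle x\rangle$ and $\langle\xi\rangle$ are interchangeable in front of it.

*Step 2: the marginals.* On $B_\rho$ we have $u_1=\varphi-h\ell$. So the measures $e^{\psi(y)/h}\pi_y^*$ and $e^{v_1(y)/h}p_1(\cdot|y)$ agree there. For $|y|\le\rho/8$, both $\pi_y^*$ and $p_1(\cdot|y)$ give mass $O(e^{-c/h})$ to $B_\rho^c$, by (3.3) and (4.5). Hence $e^{(\psi(y)-v_1(y))/h}=1+O(e^{-c/h})$ for these $y$.

For $|x|\le\rho/32$, the same two estimates show that $|y|>\rho/8$ contributes $O(e^{-c/h})$ both to $\pi_x$ and to $\int p_1(x|y)\,dy$. Therefore
$$\lambda(x)=\int p_1(x|y)\,\chi(y)\mu(y)\,dy+O(e^{-c/h})\qquad(|x|\le\rho/32). \tag{4.6}$$

Put $\bar\mu=\chi P_\mu$ and $\Lambda_t(x)=\int p_t(x|y)\bar\mu(y)\,dy$. By (4.5), (4.6) and the boundedness of $\Lambda_1$,
$$|\Lambda_1-\chi P_\lambda|\le C\langle x\rangle^{\bar s}\quad\text{on }\mathbb R^d. \tag{4.7}$$

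For $t=0$, all derivatives of $D^2Q_0$ and $\ell_0$ are bounded. So every $\xi$-derivative of the right side of (4.4), which we call $n(\xi,z)$, is bounded by $Ce^{-c|z|^2}$. With $Q_0^*$ the Legendre transform,
$$\Lambda_0(x)=\int\Big[n(\xi,z)\,\bar\mu(\nabla Q_0(\xi))\det D^2Q_0(\xi)\Big]_{\xi=x-\sigma z}dz,\qquad v_0=Q_0^*+h\log\big(\sigma^dZ_0\circ\nabla Q_0^*\big).$$
It follows that, uniformly in $h$,
$$|D^m\Lambda_0|+|D^mv_0|\le C. \tag{4.8}$$

*Step 3: an equation for $F$.* We have $\partial_tp_t=-h^{-1}p_t\,\big(F-\int Fp_t\big)$. So for every Schwartz function $\zeta$,
$$\int\zeta\,(\Lambda_0-\Lambda_1)=\frac1{2h}\iint(\zeta(x)-\zeta(x'))(F(x)-F(x'))\,\mathcal K(x,x')\,dx\,dx',$$
where $\mathcal K(x,x')=\int_0^1\!\int p_t(x|y)p_t(x'|y)\bar\mu(y)\,dy\,dt$. Substituting $y=\nabla Q_t(\xi)$ and using (4.5), we find
$$|\mathcal K(x,x')-a\,\mathcal N_{2\Sigma_*}(x-x')|\le\langle x\rangle^\alpha\,\Gamma(x-x'),\qquad a=\mu(0)\det A\simeq1 .$$
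By (4.3), $|F(x)-F(x')|\,\Gamma(x-x')\le\sigma\langle x\rangle^{s+1}\Gamma(x-x')$. Write $\zeta(x)-\zeta(x')$ as an integral of $\nabla\zeta$ along the segment. This produces another factor $\sigma$, and we obtain
$$\Big|\frac ah\int F\,(\zeta-\mathcal N_{2\Sigma_*}*\zeta)-\int\zeta\,(\Lambda_0-\Lambda_1)\Big|\le C\int|\nabla\zeta|\,\langle x\rangle^{s+1+\alpha}. \tag{4.9}$$

*Step 4: telescoping.* Let $\sigma\le r\le1$ and $\frac12r^2I\le\Sigma\le2r^2I$. For $0\le i\le\lceil1/h\rceil$, put
$$\zeta_i=D^m\mathcal N_{\Sigma+2i\Sigma_*},\qquad r_i=(r^2+ih)^{1/2}\le2 .$$
Then $\mathcal N_{2\Sigma_*}*\zeta_i=\zeta_{i+1}$. Integration by parts and (4.8) give $|\int\zeta_i(\Lambda_0-\chi P_\lambda)|\le C$. By (4.7) and (4.9),
$$\Big|\int F(\zeta_i-\zeta_{i+1})\Big|\le Ch\big(1+r_i^{\bar s-m}+r_i^{s+\alpha-m}\big)\le Ch\,r_i^{s'-m}.$$
For $i=\lceil1/h\rceil$ we have $|\int F\zeta_i|\le C$. Since $m>s'+2$ and $r^2\ge h$, summing over $i$ gives
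$$|D^m(F*\mathcal N_\Sigma)(0)|\le Cr^{s'+2-m}. \tag{4.10}$$
By (4.3), $hF_2$ satisfies the same bound, and hence so does $F_1$. The translate of $\tilde\varphi$ differs from $F_1$ by a bounded function which on $B_\rho$ is a polynomial with bounded coefficients. That function contributes $O(1)$ to the left side of (4.1). This proves (4.1).

*Step 5: the entropic scale.* Let $y\in\mathbb C^d$ with $|y|\le\sigma$. By (4.5) with $\xi=0$,
$$M_t(y):=\int e^{x\cdot y/h}p_t(x|0)\,dx=e^{y\cdot A^{-1}y/(2h)}+O(\sigma^\alpha).$$
So $|M_t|\simeq1$ for small $h$, and $v_t=v_t(0)+h\log M_t$ extends holomorphically to this ball. Since $|F|\le C\langle x\rangle^{s+2}$,
$$\partial_tv_t(y)=-\frac1{M_t(y)}\int Fe^{x\cdot y/h}p_t(x|0)\,dx=-(F*\mathcal N_{\Sigma_*})(A^{-1}y)+O(\sigma^{s+2+\alpha}).$$
The difference $e^{\psi(y)/h}-e^{v_1(y)/h}$ consists of two integrals over $B_\rho^c$, each bounded in modulus by its value at $\operatorname{Re}y$. By Step 2 and $|M_1|\simeq1$, the difference is $O(e^{-c/h})\,|e^{v_1(y)/h}|$. Hence
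$$\psi(y)=v_0(y)-(F*\mathcal N_{\Sigma_*})(A^{-1}y)+O(\sigma^{s+2+\alpha}),$$
with a holomorphic remainder. Cauchy's estimates, (4.8), and (4.10) with $\Sigma=\Sigma_*$ now give (4.2). ∎

*Proof of Theorem 1(b).* For $R\in(1/3,2/5]$, let $\mathrm H(s,R)$ be the statement that $\nabla\varphi$ is bounded in $C^{s+1}(B_R)$ and $\nabla\psi$ is bounded in $C^{s+1}(T(B_R))$, with constants as in the theorem. Part (a) gives $\mathrm H(\alpha,2/5)$. We show that $\mathrm H(s,R)$ implies $\mathrm H(s',R')$ for $R'<R$ and $s'$ as in Proposition 10.

Fix $R''\in(R',R)$. Apply the proposition to $\varphi$ on $B_{R''}$ and, exchanging roles, to $\psi$ on $T(B_{R''})$. By (3.4) and Brouwer's theorem, $T^*(T(B_{R''}))\supset B_{R''-C\sigma}$. So on a fixed neighbourhood of $\overline{B_{R'}}$ we have both (4.1) and $|D^m\varphi|\le C\sigma^{s'+2-m}$. The corresponding bounds for $\psi$ hold on a neighbourhood of $T(B_{R'})$ of fixed width.

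Write $s'+2=n+\vartheta$, with $n$ an integer and $\vartheta\in(0,1)$, and let $U_\tau=\tilde\varphi*\mathcal N_{\tau I}$. On a slightly smaller neighbourhood,
$$|D^mU_\tau|\le C\tau^{(n+\vartheta-m)/2}\qquad(m=n+1,n+2;\quad0<\tau\le1).$$
For $\tau\ge h$ this is (4.1). For $\tau<h$ it follows from the pointwise bound on $D^m\varphi$, after splitting $\tilde\varphi$ with a fixed cut-off.

The heat equation $\partial_\tau U_\tau=\frac12\Delta U_\tau$ now gives $|D^n\varphi-D^nU_\tau|\le C\tau^{\vartheta/2}$. Taking $\tau=1$ bounds $D^n\varphi$. For nearby $x,x'$, taking $\tau=|x-x'|^2$ gives
$$|D^n\varphi(x)-D^n\varphi(x')|\le C\tau^{\vartheta/2}+C|x-x'|\tau^{(\vartheta-1)/2}\le C|x-x'|^\vartheta .$$
The same argument applies to $\psi$, which proves $\mathrm H(s',R')$.

Finitely many steps reach $s'=\bar s$. The last step also gives the bounds for $m\ge k+3$; if $k=0$, use one step with $s=s'=\alpha$. Since $T(B_{1/3})\supset B_{1/4}$, the proof is complete. ∎

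## 5. Convergence to the Brenier potential

*Proof of Theorem 3.* For $h$ bounded below, the cumulant formula and compact support bound all derivatives of $\varphi_h$. As $h\to0$, $\pi$ converges weakly to $\bar\pi=(\mathrm{id},T_0)_\#\lambda$ [CDPS].

Since $D^2\varphi_0>0$ on $U$, each $y\in V$ is a subgradient of $\varphi_0$ at exactly one point. So the part of $\operatorname{supp}\bar\pi$ where $x\in U$ or $y\in V$ is the graph of $T_0|_U$, and $\mu(T_0)\det DT_0=\lambda$ on $U$.

Given $x_0\in U$, make an affine change so that $x_0=T_0(x_0)=0$, $DT_0(0)=I$ and $\lambda(0)=\mu(0)=1$. Then $E(\bar\pi,r)+\mathcal D(r)\to0$ as $r\to0$. Also
$$\limsup_{h\to0}E(\pi,r)\le2^{d+2}E(\bar\pi,2r).$$
Thus Theorem 1 applies at some fixed radius for all small $h$. A finite covering gives the uniform bound.

The convergence follows from Arzelà–Ascoli. The limit is identified by $\int\xi\cdot\nabla\varphi_h\,d\lambda=\int\xi(x)\cdot y\,d\pi\to\int\xi\cdot T_0\,d\lambda$ for test fields $\xi$. ∎

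*Proof of Theorem 4.* We may assume $h$ is small. Let $w=\varphi_h-\varphi_0$, normalised by $\int_\Omega w=0$.

*Step 1: energy.* We have
$$\int|y-T_0(x)|^2d\pi\le Ch. \tag{5.1}$$
This is known [MS]; we recall an argument based on [CDPS, CPT]. The plan $\pi$ minimises $\int\mathcal G\,d\pi+h\,\mathrm{KL}(\pi|\lambda\otimes\mu)$, where
$$\mathcal G(x,y)=\varphi_0(x)+\varphi_0^*(y)-x\cdot y\simeq|y-T_0(x)|^2\quad\text{on }\Omega\times\Omega'.$$
Cut $\Omega$ into cells $S_i$ by a grid of side $\sigma$. The competitor $\sum_i\lambda(S_i)^{-1}\lambda|_{S_i}\otimes\mu|_{T_0(S_i)}$ has value at most $dh\log(1/\sigma)+Ch$. On the other hand, Jensen's inequality gives
$$h\,\mathrm{KL}(\pi|\lambda\otimes\mu)+\tfrac12\int\mathcal G\,d\pi\ge-h\log\iint e^{-\mathcal G/(2h)}d\lambda\,d\mu\ge dh\log(1/\sigma)-Ch .$$
Subtracting proves (5.1). By Jensen's and Poincaré's inequalities, $\|w\|_{H^1(\Omega)}\le C\sigma$.

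*Step 2: a weak bound for $k\ge1$.* Let $g\in C^{0,\alpha}(\overline\Omega)$ have mean $\bar g$. Solve
$$-\operatorname{div}\big(\lambda(D^2\varphi_0)^{-1}\nabla z\big)=g-\bar g$$
with zero conormal derivative and zero mean. The coefficients are $C^{1,\alpha}$ and the boundary is $C^{2,\alpha}$, so $\|z\|_{C^{2,\alpha}}\le C\|g\|_{C^{0,\alpha}}$. With $\zeta=z\circ T_0^{-1}$,
$$\int_\Omega gw=\int\nabla\zeta(T_0(x))\cdot(y-T_0(x))\,d\pi .$$
Since $\int(\zeta(y)-\zeta(T_0(x)))\,d\pi=0$, Taylor's formula and (5.1) give
$$\Big|\int_\Omega gw\Big|\le Ch\,\|g\|_{C^{0,\alpha}}. \tag{5.2}$$

*Step 3: a local equation.* Fix $x_0\in\Omega$. Normalise and rescale as in the proof of Theorem 3, and use the construction of Proposition 10 at $x_0$. By Theorem 1(b), $D^2Q_1$ and $\ell_1$ are bounded in $C^{k,\alpha}(\mathbb R^d)$. So is
$$j=(\chi\mu)(\nabla Q_1)\det D^2Q_1 .$$
For $\varsigma\in[0,1]$, let $\mathcal J(\xi,z,\varsigma)$ be $j(\xi)$ times the right side of (4.4) at $t=1$, with $\sigma$ replaced by $\varsigma$, including in the normalisation. The functions $Q_1$ and $\ell_1$ are kept fixed. Then
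$$\|\mathcal J(\cdot,z,\cdot)\|_{C^{k,\alpha}(\mathbb R^d\times[0,1])}\le Ce^{-c|z|^2},\qquad\int\mathcal J(\xi,z,\varsigma)\,dz=j(\xi).$$
The integral in (4.6) equals, in the sense of distributions,
$$\int\mathcal J(x-\sigma z,z,\sigma)\,dz=j(x)-\sigma\operatorname{div}Y(x,\sigma),\qquad Y(x,\varsigma)=\int_0^1\!\!\int z\,\mathcal J(x-t\varsigma z,z,\varsigma)\,dz\,dt .$$
The field $Y$ is bounded in $C^{k,\alpha}$ jointly in $(x,\varsigma)$. Also $Y(x,0)=0$, because $\mathcal J(\xi,z,0)$ is even in $z$. Hence $\sigma Y(\cdot,\sigma)$ is $O(\sigma)$ in $C^{0,\alpha}$ if $k=0$, and is $O(h)$ in $C^{k-1,\alpha}$ if $k\ge1$.

The remainder $\mathcal R$ in (4.6) is exponentially small in $L^\infty$ and bounded in $C^{k,\alpha}$. By interpolation, it is $O(h)$ in $C^k$.

On $B=B_{\rho/32}$ we have $j=\mu(\nabla\varphi_h)\det D^2\varphi_h$ and $\lambda=\mu(\nabla\varphi_0)\det D^2\varphi_0$. Cofactor matrices of Hessians are divergence free, so
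$$j-\lambda=\operatorname{div}(\mathbf A\nabla w),\qquad\mathbf A=\int_0^1\mu(\nabla\varphi_0+t\nabla w)\operatorname{cof}(D^2\varphi_0+tD^2w)\,dt .$$
For smooth functions this follows by differentiating in $t$, and in general by approximation. The matrix $\mathbf A$ is uniformly elliptic and bounded in $C^{k,\alpha}$. We have shown that
$$\operatorname{div}(\mathbf A\nabla w)=\operatorname{div}(\sigma Y(\cdot,\sigma))-\mathcal R\quad\text{in }B. \tag{5.3}$$

*Step 4: conclusion.* If $k=0$, Step 1 and the interior $C^{1,\alpha}$ estimate for (5.3) [GT, Chapter 8] give $\|\nabla w\|_{C^{0,\alpha}}\le C\sigma$ on a smaller ball.

Let $k\ge1$, and put $N=\sup_{x\in B}\operatorname{dist}(x,\partial B)^{d+1}|w(x)|$. For $x\in B$ and $r=\operatorname{dist}(x,\partial B)/4$, the same interior estimate gives $|\nabla w|\le C(Nr^{-d-2}+h)$ on $B_r(x)$. Apply (5.2) to a mollifier at $x$ of radius $tr$, where $t\in(0,1)$:
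$$|w(x)|\le Ch(tr)^{-d-1}+Ctr\,(Nr^{-d-2}+h).$$
Thus $N\le CtN+C_th$, and choosing $t$ small gives $N\le Ch$. Interior Schauder estimates for (5.3) now give $\|\nabla w\|_{C^{k-1,\alpha}}\le Ch$ on a smaller ball.

A finite covering proves the first two estimates of the theorem. The third follows by interpolation with the uniform $C^{k+2,\alpha}$ bound of Theorem 3. ∎

## 6. Sharpness

**The exponent and the rate $\varepsilon^\alpha$.** Take $d=1$, $\lambda\propto1+x_+^{k+\alpha}$ on $(-1,1)$, and $\mu$ uniform on an interval. Then $\varphi_0''$ is a multiple of $\lambda$. So no uniform $C^{k+2,\beta}$ bound with $\beta>\alpha$ can hold near $0$.

Suppose the last rate in Theorem 4 were $o(\varepsilon^\alpha)$. Use Theorem 1(b) with $m=k+3$ and $\sigma=Lx$. As $x\downarrow0$, we would get
$$|\varphi_0^{(k+2)}(x)-\varphi_0^{(k+2)}(0)|\le\big(o(1)L^\alpha+CL^{\alpha-1}\big)x^\alpha,$$
which is false for large $L$.

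**The rate $\varepsilon^2$.** In Theorem 4, take $\lambda=\mu$ smooth and non-constant on $\Omega$. Then $\pi$ is symmetric. For $\xi\in C_c^\infty(\Omega;\mathbb R^d)$,
$$-2\int\xi\cdot(\nabla\varphi_h-x)\,d\lambda=\int(\xi(y)-\xi(x))\cdot(y-x)\,d\pi=h\int\operatorname{div}\xi\,d\lambda+o(h).$$
The last equality uses Taylor's formula, the tail bound (3.3), and the local estimates $\nabla\varphi_h-x=O(h)$ and $D^2\varphi_h\to I$. Thus $(\nabla\varphi_h-x)/h\to\frac12\nabla\log\lambda\not\equiv0$ in distributions, in agreement with [MP].

**Failure at the boundary.** Let $\lambda=\mu$ be uniform on $[0,1]$, so that we may take $\psi=\varphi_h$. If the functions $\varphi_h''$ were equicontinuous on $[0,1]$, Theorem 3 would give $\varphi_h''\to1$ uniformly.

The conditional law at $x=0$ has density proportional to $e^{-\varphi_h/h}$ on $[0,1]$, and $\varphi_h'(0)>0$. Comparison with a half-Gaussian would bound its second moment by $(1+o(1))h$. For a log-concave law on a half-line, the variance is at most half the second moment. So $\varphi_h''(0)\le\frac12+o(1)$, a contradiction. Hence the global Hessian bound of [CKX] cannot be improved to a global uniform modulus of continuity, and the restriction to the interior is necessary.

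## References

[B] R. Berman, The Sinkhorn algorithm, parabolic optimal transport and geometric Monge–Ampère equations, *Numer. Math.* 145 (2020).

[BDG] S. Baasandorj, S. Di Marino, A. Gerolin, $C^{1,\alpha}$-regularity for Schrödinger potentials of Shannon-entropy regularized optimal transport, arXiv:2506.09302.

[BGN] E. Bernton, P. Ghosal, M. Nutz, Entropic optimal transport: geometry and large deviations, *Duke Math. J.* 171 (2022).

[C1] L. Caffarelli, The regularity of mappings with a convex potential, *J. Amer. Math. Soc.* 5 (1992).

[C2] L. Caffarelli, Boundary regularity of maps with convex potentials II, *Ann. of Math.* 144 (1996).

[Ca] S. Campanato, Proprietà di una famiglia di spazi funzionali, *Ann. Scuola Norm. Sup. Pisa* 18 (1964).

[CDPS] G. Carlier, V. Duval, G. Peyré, B. Schmitzer, Convergence of entropic schemes for optimal transport and gradient flows, *SIAM J. Math. Anal.* 49 (2017).

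[CKX] X. Cheng, L. Koch, H. Xiao, Global regularity and sparsity for regularised optimal transport, arXiv:2610.01928.

[CP] S. Chewi, A.-A. Pooladian, An entropic generalization of Caffarelli's contraction theorem via covariance inequalities, arXiv:2203.04954.

[CPT] G. Carlier, P. Pegon, L. Tamanini, Convergence rate of general entropic optimal transport costs, *Calc. Var. PDE* 62 (2023).

[DF] G. De Philippis, A. Figalli, Partial regularity for optimal transport maps, *Publ. Math. IHÉS* 121 (2015).

[E] L. C. Evans, Quasiconvexity and partial regularity in the calculus of variations, *Arch. Ration. Mech. Anal.* 95 (1986).

[GK1] R. S. Gvalani, L. Koch, Uniform large-scale $\varepsilon$-regularity for entropic optimal transport, arXiv:2501.07539.

[GK2] R. S. Gvalani, L. Koch, Sparsity and uniform regularity for regularised optimal transport, arXiv:2601.05130.

[GN] A. González-Sanz, M. Nutz, Geometry and convergence of quadratically regularized optimal transport I, arXiv:2609.20400.

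[GO] M. Goldman, F. Otto, A variational proof of partial regularity for optimal transportation maps, *Ann. Sci. Éc. Norm. Supér.* 53 (2020).

[GT] D. Gilbarg, N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, Springer, 2001.

[L] P. López-Rivera, A uniform rate of convergence for the entropic potentials in the quadratic Euclidean setting, *ESAIM: COCV* 32 (2026), 27.

[MP] G. Mulcahy, S. Pal, Diffusion approximations to Schrödinger bridges and the convergence of entropic potentials, arXiv:2609.22595.

[MS] H. Malamut, M. Sylvestre, Convergence rates of the regularized optimal transport: disentangling suboptimality and entropy, *SIAM J. Math. Anal.* 57 (2025).

[N] M. Nutz, *Introduction to Entropic Optimal Transport*, lecture notes, Columbia University, 2022.

[PN] A.-A. Pooladian, J. Niles-Weed, Entropic estimation of optimal transport maps, arXiv:2109.12004.

[T] M. Talagrand, Transportation cost for Gaussian and other product measures, *Geom. Funct. Anal.* 6 (1996).

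[U] J. Urbas, On the second boundary value problem for equations of Monge–Ampère type, *J. Reine Angew. Math.* 487 (1997).
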